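# Steiner systems appear as soon as every $r$-set is covered

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $q>r\ge2$ and let $n$ satisfy the divisibility conditions for an $(n,q,r)$-Steiner system. We prove that, with high probability, the random $q$-uniform hypergraph process contains such a system at the moment when every $r$-set is first covered. This proves the threshold conjecture of Kang, Kelly, Kühn, Methuku and Osthus for all parameters. The case $(q,r)=(3,2)$ proves the sharp-threshold and hitting-time conjectures of Sah, Sawhney and Simkin. We also construct optimally spread distributions on Steiner systems.

## 1. Introduction

An *$(n,q,r)$-Steiner system* is a family of $q$-subsets of $[n]$ covering every $r$-subset exactly once. Call $n$ *admissible* if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for $0\le i<r$. Keevash [Ke14] proved that Steiner systems exist for all large admissible $n$; see also [GKLO, DP]. We ask when the binomial random hypergraph $\mathbb G^{(q)}(n,p)$ contains one. Put
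$$N=\binom nr,\qquad D=\binom{n-r}{q-r}.$$

### Previous results

The case $r=1$ is Shamir's problem. Johansson, Kahn and Vu [JKV] found its threshold, and Kahn [Ka] found the sharp threshold and the hitting time.

For Steiner triple systems, Sah, Sawhney and Simkin [SSS] showed that the threshold is $n^{-1+o(1)}$. Kang, Kelly, Kühn, Methuku and Osthus [KKKMO] improved this to $O(\log^2n/n)$. Jain and Pham [JP] and Keevash [Ke22] then obtained the correct order $\log n/n$. The sharp threshold $2\log n/n$ and the hitting-time statement are Conjectures 1.6 and 1.7 of [SSS].

For general parameters, [KKKMO] conjectured that the threshold is $n^{r-q}\log n$. Simkin [Si] had conjectured the case $q=r+1$. To my knowledge, even the exponent was unknown for every pair with $r\ge2$ other than $(3,2)$. For $r=2$, Delcourt, Kelly and Postle [DKP] proved the upper bound $n^{-(q-6)/2}$, which has about half the conjectured exponent. They also explained why spread boosters of bounded size cannot close this gap. For $r\ge3$ the known bounds had the form $n^{-\varepsilon}$ [Si, DKP].

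### New results

Fix $q>r\ge2$, and let $n\to\infty$ through admissible values.

**Theorem 1.** *Order the $q$-subsets of $[n]$ uniformly at random. With probability $1-o(1)$, the shortest initial segment that covers every $r$-set contains an $(n,q,r)$-Steiner system.*

**Corollary 2.** *For fixed $c\in\mathbb R$ and $p=(\log N+c)/D$, the probability that $\mathbb G^{(q)}(n,p)$ contains an $(n,q,r)$-Steiner system tends to $\exp(-\mathrm e^{-c})$.*

A random set $S$ is *$a$-spread* if $\mathbb P(S_0\subseteq S)\le a^{|S_0|}$ for every fixed set $S_0$.

**Theorem 3.** *There is an $O(1/D)$-spread random $(n,q,r)$-Steiner system.*

### Method

The blocks of an absorber are too strongly correlated to lie in a sparse random hypergraph. We eliminate them by a global argument, in place of the local spread boosters of [SSS, DKP].

1. The $r$-graph covered by a sparse *random* packing has a well-spread decomposition (Section 3).
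2. Pajor's form of the Sauer–Shelah lemma turns this average-case statement into a worst-case one. With the help of some spare random blocks, *every* subset of a suitable set of blocks can be re-decomposed in a spread way (Section 4).
3. The blocks of a randomized absorber split into boundedly many classes, each spread on its own. Step 2 applies to each class separately, so correlations between the classes do no harm (Section 5).

For the hitting time, the early part of the process covers everything outside a random graph of density $o(1)$. Averaged over that graph, the rest of the system is $o(1/D)$-spread. A negligible amount of sprinkling therefore completes it (Sections 6–8).

## 2. Notation and tools

Let $k=\binom qr\ge3$, $h=\binom{q+r}{r}$ and $j=\lceil\log^2n\rceil$. Implicit constants depend only on $q$, $r$ and previously fixed constants. *W.h.p.* means with probability $1-o(1)$, and *w.v.h.p.* means with probability $1-n^{-\omega(1)}$.

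We call $r$-sets *edges*, sets of edges *graphs*, and $q$-sets *blocks*. Write $\mathcal E=\binom{[n]}r$ and $\mathcal Q=\binom{[n]}q$. Each edge lies in $D$ blocks, and two distinct edges lie in $O(D/n)$ common blocks.

The *shadow* $\partial T$ of a block is its set of $k$ edges, and $\partial M=\bigcup_{T\in M}\partial T$. A block *avoids* a graph if its shadow is disjoint from that graph. Two blocks *clash* if they share an edge. A *packing* is a set $M$ of pairwise non-clashing blocks, and we call it a *decomposition* of $\partial M$.

A graph is *divisible* if, for $0\le i<r$, the number of its edges containing any given $i$-set is divisible by $\binom{q-i}{r-i}$. We write $\Delta(G)$ for the maximum number of edges of $G$ containing an $(r-1)$-set.

Let $\mathrm{Po}(x)$ be the random multiset of blocks whose multiplicities are independent Poisson variables of mean $x/D$. For a multiset $Z$, let $\mathrm{iso}(Z)$ be the packing of those blocks that have multiplicity one and clash with no other member. A union bound gives:

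- **(P)** If $x=n^{-\Omega(1)}$, then with probability $1-O(1/n)$ every edge lies in $O(1)$ members of $\mathrm{Po}(x)$.

We use three elementary facts about spread.

- **(S1)** If $S$ is $a$-spread, and $S'$ is $b$-spread given any value of $S$, then $S\cup S'$ is $(a+b)$-spread.
- **(S2)** Conditioning an $a$-spread set on an event of probability $x$ leaves it $(a/x)$-spread.
- **(S3)** An $n^{-\Omega(1)}$-spread graph w.v.h.p. has $\Delta\le n^{1-\Omega(1)}$.

The following are the results we quote.

**(T1) Spread theorem [FKNP].** There is an absolute constant $K$ with the following property. If $S$ is an $a$-spread random subset of $\Gamma$ and $p\ge Ka\log|\Gamma|$, then a $p$-random subset of $\Gamma$ contains some possible value of $S$ with probability at least $3/4$. By independent repetition, this probability tends to $1$ if $p/(a\log|\Gamma|)\to\infty$.

**(T2) Finner's inequality [Fi].** Let $f_1,\dots,f_m\ge0$ be functions of independent variables, with each variable read by at most $b$ of the functions. Then $\mathbb E\prod f_i\le\prod(\mathbb Ef_i^b)^{1/b}$.

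Suppose also that $f_i\in[0,1]$ and $b\le\beta m$, and let $f=\frac1m\sum f_i$. Hoeffding's lemma then gives $\mathbb E\exp(t(f-\mathbb Ef))\le\exp(\beta t^2/8)$. By Jensen's inequality, the same bound holds if $f$ is a convex combination of such averages. In both cases
$$\mathbb P(|f-\mathbb Ef|\ge u)\le2\exp(-2u^2/\beta).\tag{2.1}$$

**(T3) Local lemma distribution [HSS].** Consider finitely many bad events determined by independent variables. Suppose that for each bad event $E$, the bad events sharing a variable with $E$, including $E$ itself, have total probability at most $s\le1/4$. Then with positive probability no bad event occurs. Conditioning on this multiplies the probability of any event determined by $m$ variables by at most $(1-2s)^{-m}$. (Take $x_E=2\mathbb P(E)$ in the usual formulation.)

**(T4) Pajor's lemma [Pa].** A family $\mathcal A$ of subsets of a finite set shatters at least $|\mathcal A|$ sets. Here $J$ is *shattered* if $\{A\cap J:A\in\mathcal A\}=2^J$.

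**(T5) Absorbers [GKLO; see also DKP2].** For every divisible graph $L$ there is a graph $A$, on a possibly larger vertex set, such that no edge of $A$ lies inside $V(L)$ and both $A$ and $A\cup L$ have decompositions.

**(T6) Refined omni-absorbers [DP].** There is $C=C(q,r)$ such that for every $X\subseteq\mathcal E$ with $\Delta(X)\le n/C$ there are $A_0\subseteq\mathcal E\setminus X$ and $\mathcal F_0\subseteq\mathcal Q$ satisfying the following.

- $\Delta(A_0)\le C\max\{\Delta(X),n^{1-1/r}\log n\}$.
- Each block of $\mathcal F_0$ has all its edges in $X\cup A_0$, and at most one in $X$.
- Each edge lies in at most $C$ blocks of $\mathcal F_0$.
- For every divisible $L\subseteq X$, the family $\mathcal F_0$ contains a decomposition of $L\cup A_0$.

**(T7) Nibble with reserves [DP2; stated in DP].** Given disjoint graphs $G,Y$, call a block *inner* if all its edges are in $G$. Call it *outer* if one edge is in $G$ and the others are in $Y$. There are $\alpha,d_0>0$, depending only on $k$, such that the following holds for $d\ge d_0$. Let $\mathcal H$ be a family of inner and outer blocks in which:

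- each edge of $G$ lies in between $d-d^{0.96}$ and $d$ inner blocks, and in at least $d^{1-\alpha}$ outer blocks;
- each edge of $Y$ lies in at most $d$ blocks;
- any two edges lie in at most $d^{0.96}$ common blocks.

Then $\mathcal H$ contains a packing whose shadow contains $G$.

## 3. Shadows of random packings

Let $\rho=n^{-\xi}$, where the constant $0<\xi\le1/(4k)$ will be fixed in Section 5. Put
$$\kappa=\rho^{1/2-k}/D.$$
Call a graph *flexible* if it has a $\kappa$-spread random decomposition. An edge-disjoint union of flexible graphs is flexible, since we can decompose the parts independently.

**Proposition 3.1.** *Let $Z\sim\mathrm{Po}(2\rho)$ and let $M$ be a uniformly random subset of $\mathrm{iso}(Z)$. Then w.v.h.p. $\partial M$ is flexible.*

*Proof.* We may take $Z=Z_0+Z_1$, where $Z_0,Z_1\sim\mathrm{Po}(\rho)$ are independent, and
$$M=I(Z_0,Z_1):=Z_0\cap\mathrm{iso}(Z_0+Z_1).$$
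We construct a stationary Markov chain that preserves $\partial M$ and quickly resamples every block of $M$.

**Step 1: cells and cores.** We use the maximal-link idea from [ALWZ]. Let $\Lambda=\rho^{2/3-k}$. For each decomposable graph $G$, with $ka$ edges say, partition its decompositions into *cells* as follows.

Let $\mathcal R$ be the family of decompositions not yet assigned. While $\mathcal R\neq\emptyset$, choose an inclusion-maximal set $F$ of blocks for which $\mathcal R_F=\{B\in\mathcal R:F\subseteq B\}$ satisfies
$$|\mathcal R_F|\ge(\Lambda/D)^{|F|}|\mathcal R|.$$
Declare $\mathcal R_F$ to be a cell with *core* $F$. This partition has two properties.

- **(C1)** If $B$ is uniform in a cell with core $F$, then $B\setminus F$ is $(\Lambda/D)$-spread.
- **(C2)** For each $x$, at most $D^a\Lambda^{-x}$ decompositions of $G$ have a core of size at least $x$.

Property (C1) follows from the maximality of $F$. For (C2), note that $|\mathcal R_F|\le D^{a-|F|}$, because a decomposition can be completed by repeatedly choosing the block through the first uncovered edge. So when a core of size at least $x$ is first chosen, $|\mathcal R|\le D^a\Lambda^{-x}$.

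Applying a permutation $\pi$ of $[n]$ to all cells and cores gives another system satisfying (C1) and (C2). Write $F_\pi(B)$ for the core of a packing $B$ in that system.

**Step 2: a typical block is often outside the core.** Let $\pi$ be uniformly random, and let $B$ contain each block of $M$ independently with probability $1/j$. Then $\mathbb E|B|=(1-o(1))\rho N/(kj)$. Also, $B$ equals any given packing of size $a$ with probability at most $(\rho/D)^a$.

Put $\theta=(k-5/6)/(k-2/3)$ and $a_0=\rho N/j^2$. For $a\ge a_0$, property (C2) and the bound $\binom N{ka}\le(N/a)^{ka}$ give
$$\mathbb P\big(|B|=a,\ |F_\pi(B)|\ge\theta a\big)\le\binom N{ka}D^a\Lambda^{-\theta a}\Big(\frac\rho D\Big)^a\le\big(j^{2k}\rho^{1/6}\big)^a.$$
Hence $\mathbb E|F_\pi(B)|\le\theta\,\mathbb E|B|+a_0+o(1)=(\theta+o(1))\mathbb E|B|$.

We have $1-\theta=1/(6k-4)$, and the law of $(B,F_\pi(B))$ is invariant under permutations of $[n]$. Therefore, for every block $T$,
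$$\mathbb P\big(T\notin F_\pi(B)\mid T\in B\big)\ge\frac1{6k}.\tag{3.1}$$

**Step 3: every block is often outside the core.** For $T\in M$, let
$$g_T=\mathbb P\big(T\notin F_\pi(B)\mid T\in B,\ Z_0,Z_1\big).$$
Call $(Z_0,Z_1)$ *mobile* if $g_T\ge1/(7k)$ for all $T\in M$. We claim that this holds w.v.h.p.

Fix $T$ and condition on $T\in M$. By (3.1), $\mathbb Eg_T\ge1/(6k)$. Under this conditioning $Z_0=T+Z_0'$ and $Z_1=Z_1'$, where $Z_0',Z_1'$ are independent copies of $\mathrm{Po}(\rho)$ restricted to the blocks avoiding $\partial T$.

Partition $\mathcal Q$ into $K_1,\dots,K_j$ by assigning blocks independently and uniformly. Let $f_\pi(B')$ be the indicator of $T\notin F_\pi(B'\cup\{T\})$. Then
$$g_T=\mathbb E_{\pi,K_1,\dots,K_j}\ \frac1j\sum_{i=1}^jf_\pi\big(I(Z_0',Z_1')\cap K_i\big).$$
Write $x\approx y$ if, for every fixed $u>0$, w.v.h.p. $|x-y|\le u$. We apply (2.1) in two ways.

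First condition on $Z_0'+Z_1'$. Its isolated blocks belong to $Z_0'$ independently, and each of these choices affects only one of the $j$ terms. Thus $g_T\approx\mathbb E[g_T\mid Z_0'+Z_1']$.

Now condition instead on $Z_0'$. Any block clashes with at most $k$ members of the packing $\mathrm{iso}(Z_0')$. Its multiplicity in $Z_1'$ therefore affects at most $k$ terms. Thus $g_T\approx\gamma(Z_0')$, where $\gamma(Z_0')=\mathbb E[g_T\mid Z_0']$.

So $\gamma(Z_0')$ is approximated by a function of $Z_0'+Z_1'$. Exchanging the two multisets gives $\gamma(Z_0')\approx\gamma(Z_1')$. These two variables are independent and identically distributed, so they are concentrated about their median. Hence $g_T$ is concentrated about a constant. Since $0\le g_T\le1$, it follows that $g_T\approx\mathbb Eg_T$. A union bound over $T$ proves the claim.

**Step 4: the chain.** From a state $(Z_0,Z_1)$, sample $\pi$ and $B$ as in Step 2. Choose $B'$ uniformly from the cell of $B$ in the system indexed by $\pi$, and replace $B$ by $B'$ in $Z_0$. With $F=F_\pi(B)$, call the blocks of $B\setminus F$ *released* and those of $B'\setminus F$ *fresh*.

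Since $\partial B'=\partial B$, the packing $M$ becomes $(M\setminus B)\cup B'$. Its size, its shadow and the Poisson probability of the state are all unchanged. The reverse move has the same probability as the forward move. Hence the chain is stationary.

Run it for $j^2$ steps. W.v.h.p. all states visited are mobile. The probability that this happens and a given initial block is never released is at most $(1-1/(7kj))^{j^2}=n^{-\omega(1)}$. So w.v.h.p. every initial block is released at some step. In that case, every block of the final packing was fresh at some step.

Thus w.v.h.p. the initial state is such that this last event has conditional probability at least $1/2$. Fix such a state. By (C1) and (S1), the set of all fresh blocks is $(j^2\Lambda/D)$-spread. Conditioned on the event, the final packing is a $(2j^2\Lambda/D)$-spread decomposition of $\partial M$. Finally, $2j^2\Lambda/D\le\kappa$. ∎

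## 4. Erasing blocks

Let $V$ be a multiset of blocks and $Y$ a graph. A set $U$ of blocks is *$(V,Y)$-erasable* if the following holds:

> For every $B\subseteq U$ there is a set $B'\subseteq\mathrm{iso}(V)$ of blocks avoiding $Y$ such that $B\cup B'$ is a packing with flexible shadow.

Say that $V$ *handles* $(U,Y)$ if the blocks of $U$ that avoid $\partial V$ can be covered by $j$ sets, each $(V,Y)$-erasable. This property is preserved when $U$ or $Y$ is made smaller.

**Lemma 4.1.** *Let $V\sim\mathrm{Po}(3\rho/2)$ and $U\sim\mathrm{Po}(\rho)$, and let $Y$ be a binomial random graph of density at most $1/(4k)$. If these are independent, then $V$ handles $(U,Y)$ with probability $1-O(1/n)$.*

*Proof.* Form $U'$ by keeping each member of $U$ with probability $1/2$. Then $Z=U'+V\sim\mathrm{Po}(2\rho)$. Let $\mathcal A$ be the family of subsets of $\mathrm{iso}(Z)$ with flexible shadow. Let $J$ be the set of blocks of $\mathrm{iso}(Z)$ that belong to $U'$ or contain an edge of $Y$.

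Given $Z$, the blocks of $\mathrm{iso}(Z)$ lie in $J$ independently, each with probability at most $1/4+1/4$. The sets shattered by $\mathcal A$ form a down-set, so (T4) gives
$$\mathbb P(J\text{ is shattered}\mid Z)\ge|\mathcal A|\,2^{-|\mathrm{iso}(Z)|}.$$
By Proposition 3.1, the right side has expectation $1-n^{-\omega(1)}$.

Suppose $J$ is shattered, and let $B\subseteq U'\cap\mathrm{iso}(Z)$. Some member of $\mathcal A$ meets $J$ exactly in $B$. Its remaining blocks lie in $\mathrm{iso}(V)$ and avoid $Y$. Thus $U'\cap\mathrm{iso}(Z)$ is w.v.h.p. $(V,Y)$-erasable.

Now repeat the choice of $U'$ independently $j$ times. Suppose $U$ satisfies the conclusion of (P). Then each block of $U$ that avoids $\partial V$ lies in $U'\cap\mathrm{iso}(U'+V)$ with probability $\Omega(1)$ in each trial. So w.v.h.p. the $j$ sets cover all such blocks. ∎

**Lemma 4.2.** *Let $U$ be a $(\rho^2/D)$-spread set of blocks and $Y$ an $n^{-\Omega(1)}$-spread graph, with an arbitrary joint distribution. Let $V\sim\mathrm{Po}(3\rho/2)$ be independent of $(U,Y)$. Then $V$ handles $(U,Y)$ with probability $1-n^{-\Omega(1)}$.*

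*Proof.* Let $p=1-\mathrm e^{-\rho/D}$, $m=\lfloor1/(4kp)\rfloor$ and $\Gamma=\mathcal Q\sqcup(\mathcal E\times[m])$. A subset of $\Gamma$ encodes a set of blocks and, by projection, a graph. Let $\mathcal U_V$ be the up-set of subsets encoding pairs that $V$ does not handle.

A $p$-random subset of $\Gamma$ encodes a pair distributed as in Lemma 4.1, with multiplicities ignored. By Markov's inequality, with probability $1-O(1/n)$ the multiset $V$ is such that a $p$-random subset lies in $\mathcal U_V$ with probability at most $1/2$. Fix such a $V$.

Encode $(U,Y)$ by $S\subseteq\Gamma$, choosing an independent uniform copy of each edge of $Y$. Let $a=\rho^2/D$, and let $Y$ be $b$-spread with $b=n^{-\Omega(1)}$. Choose a constant $\zeta\in(0,1)$ with $a^{-\zeta}\le\rho^{-1/2}$. The probability that $S$ contains $s$ given blocks and $t$ given copies of edges is at most
$$\min(a^s,b^t)\,m^{-t}\le(a^{1-\zeta})^s\,(b^\zeta/m)^t.$$
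So $S$ is $n^{-\Omega(1)}p$-spread.

Let $x=\mathbb P(S\in\mathcal U_V)$, and suppose $x>0$. Conditioned on this event, $S$ is $(n^{-\Omega(1)}p/x)$-spread and takes its values in $\mathcal U_V$. By (T1) and the choice of $V$, we must have $x\le n^{-\Omega(1)}K\log|\Gamma|=n^{-\Omega(1)}$. ∎

## 5. The absorber

Let $\delta=n^{-1/(10h)}$, and let $X$ be a binomial random graph of density $\delta$. We first randomize the absorber given by (T6). The construction uses the fake edges of [DP] and a local lemma embedding as in [DKP].

**Lemma 5.1.** *There is a constant $C=C(q,r)$ for which one can sample, jointly with $X$, a graph $A\subseteq\mathcal E\setminus X$ and sets of blocks $U_1,\dots,U_C$ such that:*

1. *w.h.p., for every divisible $L\subseteq X$, the set $\bigcup_cU_c$ contains a decomposition of $L\cup A$;*
2. *given any value of $X$, the graph $A$ is $O(\delta^{1/C})$-spread;*
3. *each $U_c$ is $O(\delta/D)$-spread.*

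*Proof.* W.h.p. $\Delta(X)\le2\delta n$. If this fails, let $A$ and all $U_c$ be empty. Otherwise take $A_0,\mathcal F_0$ from (T6). For $s<r$, every $s$-set then lies in $O(\delta n^{r-s})$ blocks of $\mathcal F_0$.

**An abstract absorber.** We add *new* vertices outside $[n]$, using different ones at each step.

For each $e\in A_0$, extend $e$ to a block $Q$ with new vertices. Extend each $f\in\partial Q\setminus\{e\}$ to a block $Q_f$ with further new vertices, and put $F_e=\bigcup_f(\partial Q_f\setminus\{f\})$. As indicator vectors,
$$F_e-e=\sum_f\partial Q_f-\partial Q.$$
Therefore, for each $T\in\mathcal F_0$, the graph
$$L_T=(\partial T\cap X)\cup\bigcup_{e\in\partial T\cap A_0}F_e$$
is divisible. Attach to it an absorber $A_T$ from (T5), using new vertices. There are only boundedly many isomorphism types of $L_T$, so we may take $A_T$ of bounded size.

Let $A_1$ be the union of all the $F_e$ and all the $A_T$. This union is edge-disjoint. For each $T$ fix decompositions of $A_T$ and $A_T\cup L_T$, and let $\mathcal F_1$ consist of all their blocks.

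Suppose $B\subseteq\mathcal F_0$ decomposes $L\cup A_0$. Then the graphs $A_T\cup L_T$ for $T\in B$, together with the graphs $A_T$ for $T\notin B$, partition $L\cup A_1$. So $\mathcal F_1$ contains a decomposition of $L\cup A_1$ for every divisible $L\subseteq X$.

Call the intersection of an edge or block with $[n]$ its *root*. The construction has the following properties.

- Each new vertex, and each edge of $X$, lies in $O(1)$ blocks of $\mathcal F_1$. Every edge of $A_1$ lies in some block of $\mathcal F_1$.
- Roots of edges of $A_1$ have size less than $r$.
- The root of a block of $\mathcal F_1$ either has size less than $r$ or is an edge of $X$. This is because $A_T\cup L_T$ has at most one edge inside $[n]$.
- For $s<r$, each $s$-set is the root of $O(\delta n^{r-s})$ edges and blocks. This is because all roots arising from $A_T\cup L_T$ lie in $T$.

**Embedding.** Let $\phi$ fix $[n]$ and map the new vertices independently and uniformly into $[n]$. There are two kinds of bad event: two vertices of a block of $\mathcal F_1$ have the same image, or two distinct edges of $X\cup A_1$ map onto the same $r$-set.

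For each $e\in\mathcal E$, summing over roots gives
$$\sum_{f\in A_1}\mathbb P(\phi(f)=e)=\sum_{I\subsetneq e}O(\delta n^{r-|I|})\,n^{|I|-r}=O(\delta).\tag{5.1}$$
Fix $f\in A_1$. By (5.1) and independence, its collisions with edges of $A_1$ sharing no new vertex with it have total probability $O(\delta)$. Its collisions with edges of $X$ have total probability at most $\Delta(X)/n$. Each of the $O(1)$ remaining collisions has probability $O(1/n)$, as does each bad event of the first kind.

So the bad events involving any one new vertex have total probability $O(\delta)$, and each bad event involves $O(1)$ new vertices. By (T3) we may condition on there being no bad event. After this conditioning, any $m$ new vertices take prescribed values with probability at most $(2/n)^m$.

Put $A=\phi(A_1)$. Then $A$ is disjoint from $X$, and $\phi(\mathcal F_1)$ contains a decomposition of each $L\cup A$.

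**Spread.** For a large constant $C$, colour the edges of $A_1$ with $C$ colours so that edges of the same colour share no new vertex. By the count in (5.1), the image of each colour class is $O(\delta)$-spread given $X$. If $E\subseteq A$, then one of these images contains at least $|E|/C$ edges of $E$. Hence
$$\mathbb P(E\subseteq A\mid X)\le C\,2^{|E|}\,O(\delta)^{|E|/C},$$
which proves (2).

Similarly, colour $\mathcal F_1$ with $C$ colours so that blocks of the same colour share neither a new vertex nor an edge of $X$. Let $U_c$ be the image of class $c$. Then (1) holds.

If $S\subseteq U_c$, the blocks $Q\in S$ have preimages in class $c$, with roots $I_Q\subseteq Q$. Those roots that have size $r$ are distinct edges of $X$. There are at most $2^{q|S|}$ choices of roots. Fix one, condition on $X$, and sum over the preimages.

A root of size $s<r$ contributes a factor $O(\delta n^{r-s})n^{s-q}=O(\delta/D)$. A root of size $r$ contributes $O(1/D)\mathbf 1[I_Q\in X]$. Taking the expectation over $X$ proves (3). ∎

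Now fix $\xi=1/(30hC)$. For large $n$, the graph $X$ is then $\rho$-spread, $A$ is $\rho$-spread given $X$, and each $U_c$ is $(\rho^2/D)$-spread.

Independently of all this, let $V\sim\mathrm{Po}(\bar\rho)$, where $\bar\rho=\frac32Cj^2\rho$. Let $P$ be the set of blocks of $\mathrm{iso}(V)$ that avoid $X\cup A$, and put
$$H=X\cup A\cup\partial P.$$
Call a graph $E$ *thin* if, for every $e\in\mathcal E$,
$$\frac1D\sum_{T\supseteq e}\bar\rho^{\,-|(\partial T\setminus\{e\})\cap E|}\le3^k.\tag{5.2}$$
Subgraphs of thin graphs are thin.

**Lemma 5.2.** *The graph $\partial V$ is $n^{-\Omega(1)}$-spread and is w.v.h.p. thin. For every thin graph $E$,*
$$\mathbb P(E\subseteq\partial V)\le O(\bar\rho)^{|E|}.$$

*Proof.* For any graph $E$ and any $z\ge1$, the Poisson generating function gives
$$z^{|E|}\,\mathbb P(E\subseteq\partial V)\le\mathbb Ez^{|E\cap\partial V|}\le\exp\Big(\frac{\bar\rho}D\sum_{T\in\mathcal Q}\big(z^{|\partial T\cap E|}-1\big)\Big).$$
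Taking $z=\bar\rho^{-1/k}$ shows that $\partial V$ is $\mathrm e\bar\rho^{1/k}$-spread. If $E$ is thin and $z=1/\bar\rho$, then the exponent is at most $3^k|E|$. This proves the last assertion.

If $|E|=k-1$ and $z=1/\bar\rho$, the exponent is at most $k-1+O(\bar\rho^{-k}/n)\le k$. So the left side of (5.2), evaluated at $\partial V$, has mean at most $\mathrm e^k$.

The terms of that sum are at most $\bar\rho^{-k}$. The multiplicity of a block $T'$ affects the term $T$ only if $T$ meets $T'\setminus e$, which holds for an $O(1/n)$ proportion of the terms. By (2.1), a deviation of $1$ has probability $\exp(-\Omega(\bar\rho^{2k}n))=n^{-\omega(1)}$. Since $\mathrm e^k+1\le3^k$, the graph $\partial V$ is w.v.h.p. thin. ∎

In particular, by (S1), the graph $X\cup A\cup\partial V$ is $n^{-\Omega(1)}$-spread, and so is its subgraph $H$.

**Proposition 5.3.** *W.h.p., $A$ is divisible and for every divisible $L\subseteq X$ there is $P'\subseteq P$ such that $L\cup A\cup\partial P'$ is flexible.*

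*Proof.* Divisibility of $A$ follows from Lemma 5.1(1) with $L=\emptyset$.

Write $V$ as a sum of independent multisets $V_{c,i}\sim\mathrm{Po}(3\rho/2)$, where $c\in[C]$ and $i\in[j^2]$. Let
$$Y_{c,i}=X\cup A\cup\bigcup_{(c',i')\ne(c,i)}\partial V_{c',i'}.$$
This graph is $n^{-\Omega(1)}$-spread, and $V_{c,i}$ is independent of $(U_c,Y_{c,i})$. By Lemma 4.2 and a union bound, w.h.p. every $V_{c,i}$ handles $(U_c,Y_{c,i})$. By (P), w.h.p. every block avoids all but $O(1)$ of the graphs $\partial V_{c,i}$. Assume both events, together with the event in Lemma 5.1(1).

For each $(c,i)$, independently choose one of the corresponding $j$ erasable sets at random, and call it $U_{c,i}$. A given block of $U_c$ is missed by all these sets with probability at most $(1-1/j)^{j^2-O(1)}=n^{-\omega(1)}$. So we can fix choices that cover $\bigcup_cU_c$.

Given $L$, take a decomposition of $L\cup A$ inside $\bigcup_cU_c$, and partition it into sets $B_{c,i}\subseteq U_{c,i}$. Erasability supplies sets $B'_{c,i}\subseteq\mathrm{iso}(V_{c,i})$ whose blocks avoid $Y_{c,i}$. These sets are therefore disjoint subsets of $P$. Let $P'$ be their union.

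The flexible graphs $\partial(B_{c,i}\cup B'_{c,i})$ partition $L\cup A\cup\partial P'$, so this graph is flexible. ∎

## 6. Covering down

Call a graph $G$ *$(\sigma,\varepsilon)$-typical* if the following holds for all $I\subseteq[n]$ and $s$ with
$$(|I|,s)\in\{(r,q),\ (r,q+r),\ (q,q+r)\}.$$
Among the $s$-sets $J\supseteq I$, the proportion satisfying $\binom Jr\setminus\binom Ir\subseteq G$ is $(1\pm\varepsilon)\sigma^{\binom sr-\binom{|I|}r}$.

The next lemma combines the regularity boosting of [GKLO] with repeated sparsification under the local lemma distribution, in the spirit of [JP].

**Lemma 6.1.** *There is $\varepsilon_0=\varepsilon_0(q,r)>0$ such that the following holds for each fixed $c\in(0,1)$. Let $\delta\le\sigma\le1$ and $D_\sigma=\sigma^{k-1}D$. Let $G,Y$ be disjoint graphs such that:*

- *$G$ is $(\sigma,\varepsilon_0)$-typical;*
- *each edge of $G$ lies in at least $cD_\sigma$ blocks whose other edges are in $Y$;*
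- *each edge lies in at most $D_\sigma/c$ blocks whose other edges are in $G\cup Y$.*

*Then there is an $O(1/D_\sigma)$-spread random packing $M$ with $G\subseteq\partial M\subseteq G\cup Y$.*

*Proof.* We use the terms inner and outer as in (T7).

**Weights.** The inclusion matrix between the $r$-subsets and the $q$-subsets of a $(q+r)$-set $J$ is invertible [Go]. So for each edge $e\subseteq J$ there are weights $\psi_{J,e}(T)=O(1)$ on the blocks $T\subseteq J$ whose sum is $1$ at $e$ and $0$ at every other edge.

For $e\in G$, let $\mathcal J_e$ be the family of $(q+r)$-sets that contain $e$ and have all their edges in $G$. Write the number of inner blocks through $e$ as $(1-x_e)D_\sigma$, so that $|x_e|\le\varepsilon_0$. Give each inner block the weight
$$w(T)=\frac1{D_\sigma}+\sum_{e\in G}\frac{x_e}{|\mathcal J_e|}\sum_{J\in\mathcal J_e,\ J\supseteq T}\psi_{J,e}(T).$$
The inner weights sum to exactly $1$ at each edge of $G$.

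By typicality, the double sum has $O(\sigma^{h-k}n^r)$ terms, each of size $O(\varepsilon_0\sigma^{1-h}n^{-q})$. It is therefore $O(\varepsilon_0/D_\sigma)$. For small $\varepsilon_0$ we get $0\le w(T)\le2/D_\sigma$.

Give each outer block the weight $c/(2D_\sigma)$. The outer weights sum to at most $1/2$ at every edge, and to at least $c^2/2$ at each edge of $G$.

**Sparsification.** Let $d_1=\log^{10}n$ and $d_{t+1}=\sqrt{d_t}$. Stop at the last index $u$ with $d_u\ge d_*$, where $d_*$ is a sufficiently large constant.

Form $\mathcal H_1$ by including each block independently with probability $d_1w(T)$. W.h.p. the inner and outer degrees of all edges are within $d_1^{2/3}$ of their means. The expected number of chosen blocks through two given edges is $O(d_1\sigma^{1-k}/n)\le n^{-1/2}$. So w.h.p. all these codegrees are bounded by a constant depending only on $q,r$. Condition on these events. Then $\mathcal H_1$ is $(4d_1/D_\sigma)$-spread.

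Given $\mathcal H_t$, keep each of its blocks with probability $d_{t+1}/d_t$. The bad event at an edge is that its inner or outer degree deviates from its conditional mean by more than $d_{t+1}^{2/3}$. Let $\mathcal H_{t+1}$ be the outcome conditioned on no bad event.

To justify this, note inductively that the degrees in $\mathcal H_t$, divided by $d_t$, are within $\sum_{i\le t}d_i^{-1/3}\le2d_t^{-1/3}$ of the corresponding weight sums. So each bad event has probability $\exp(-\Omega(d_{t+1}^{1/3}))$ and shares variables with $O(d_{t+1}^2)$ others. Hence (T3) applies with $s=1/d_{t+1}$.

It follows that $\mathcal H_u$ has spread at most
$$\frac{4d_u}{D_\sigma}\prod_{t=2}^u(1-2/d_t)^{-1}=O(1/D_\sigma).$$
Every outcome of $\mathcal H_u$ satisfies the hypotheses of (T7) with $d=d_u+2d_u^{2/3}$. Let $M\subseteq\mathcal H_u$ be the resulting packing. ∎

## 7. Spread completions

We use a sequence of random graphs of decreasing density, as in the edge vortex of [KKKMO].

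Fix a constant $0<\eta\le1/4$ with $(1+\eta)^h\le1+\varepsilon_0/2$. Let $\sigma_1\in[1/\log n,1/4]$ be a parameter. No implicit constant below depends on $\sigma_1$. Put $\sigma_i=2^{1-i}\sigma_1$ for $1\le i\le\ell$, where $\ell$ is determined by $\delta\le\sigma_\ell<2\delta$.

Partition $\mathcal E$ by placing each edge independently:

- in $X$ with probability $\delta$;
- in $R_i^+$ with probability $\sigma_i$, and in $X_i^+$ with probability $\eta\sigma_i$, for $1\le i\le\ell$;
- in $R_0^+$ with the remaining probability $\sigma_0$.

Note that $\sigma_0=1-O(\sigma_1)$ and $\sigma_0\ge1/3$.

Given $X$, construct $A,V,P,H$ as in Section 5, independently of the rest of the partition. Put $R_i=R_i^+\setminus H$ for $0\le i\le \ell$ and $X_i=X_i^+\setminus H$ for $1\le i\le\ell$. Also put $X_0=X_0^+=\emptyset$ and $X_{\ell+1}=X_{\ell+1}^+=X$. For $0\le i\le\ell$, let
$$E_i=R_i^+\cup X_i^+\cup X_{i+1}^+.$$
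This is a binomial random graph of density at most $3\sigma_i$.

We call all this data a *frame* and denote it by $\Phi$. A frame is *good* if:

- the conclusion of Proposition 5.3 holds and $\partial V$ is thin;
- each of $R_i$, $X_{i+1}$, $R_i\cup X_i$ and $E_i$, for $0\le i\le\ell$, is $(\sigma,n^{-\Omega(1)})$-typical, where $\sigma$ is the total probability of the corresponding parts.

**A frame is good w.h.p.** Only typicality remains to be checked. By (S3), w.h.p. $\Delta(H)\le n^{1-\Omega(1)}$. The graphs $X$ and $E_i$ are binomial. Given $X$ and $H$, each of the other graphs is a binomial subgraph of $\mathcal E\setminus H$ of density $\sigma/(1-\delta)$.

In the definition of typicality, only an $O(\Delta(H)/n)$ proportion of the sets $J$ contain an edge of $H$ that is not inside $I$. So the expected proportions are correct up to a factor $1\pm n^{-\Omega(1)}$, and they are $\Omega(\delta^h)=\Omega(n^{-1/10})$. Each edge affects an $O(1/n)$ proportion of the sets $J$. By (2.1), w.v.h.p. all deviations are at most $n^{-1/3}$, as required.

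The same observation shows that deleting $\sqrt n$ edges preserves these typicality statements.

Call a packing a *start* for $\Phi$ if its shadow contains $R_0$, is disjoint from $H$, and has at most $\sqrt n$ edges outside $R_0\cup X_1$.

**Proposition 7.1.** *Let $\mathcal G$ be a set of good frames of probability at least $1/2$. Suppose a start $M^\Phi$ is given for each $\Phi\in\mathcal G$. Sample $\Phi$ conditioned on $\mathcal G$. Then there is a random decomposition $S$ of $\mathcal E\setminus\partial M^\Phi$ whose law, averaged over $\Phi$, is $O(\sigma_1/D)$-spread.*

*Proof.* For $i=1,\dots,\ell$ in turn, let $G_i$ be the uncovered part of $R_i\cup X_i$, and let $Y_i=X_{i+1}\setminus\partial M^\Phi$. We apply Lemma 6.1 to $(G_i,Y_i)$ with $\sigma=\sigma_i$.

Inductively, $R_i\setminus\partial M^\Phi\subseteq G_i\subseteq R_i\cup X_i$. So $G_i$ is $(\sigma_i,\varepsilon_0)$-typical by the choice of $\eta$. The other two hypotheses hold with a constant $c=c(q,r)$. Indeed, $X_{i+1}$ is typical with density at least $\eta\sigma_i/4$, and $G_i\cup Y_i\subseteq E_i$.

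We obtain a packing $M_i$ with $G_i\subseteq\partial M_i\subseteq G_i\cup Y_i$. Given the frame and all earlier choices, it is $a_i$-spread, where $a_i=O(\sigma_i^{1-k}/D)$.

After step $\ell$ the uncovered graph is $L\cup A\cup\partial P$ for some $L\subseteq X$. The graphs $\mathcal E$ and $A$ are divisible, as are shadows of packings, so $L$ is divisible. Take $P'$ from Proposition 5.3, and let $M_*$ be a $\kappa$-spread decomposition of $L\cup A\cup\partial P'$. Put
$$S=M_1\cup\dots\cup M_\ell\cup(P\setminus P')\cup M_*.$$

To bound the spread, it suffices to consider a fixed packing $B$. Fix a partition $B=B_1\sqcup\dots\sqcup B_\ell\sqcup B_P\sqcup B_*$. Given $\Phi$, the probability that each part lies in the corresponding part of $S$ is at most
$$\kappa^{|B_*|}\prod_ia_i^{|B_i|}.$$
This probability is zero unless there is a partition $\partial B_*=F_X\sqcup F_A\sqcup F_V$, with $F_V$ thin, such that
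$$\partial B_i\subseteq E_i\ \text{ for all }i,\qquad F_X\subseteq X,\qquad F_A\subseteq A,\qquad B_P\subseteq V,\qquad F_V\subseteq\partial V.$$

Fix such a partition of $\partial B_*$ and consider these five conditions for an unconditioned frame. The first two concern distinct edges of the random partition of $\mathcal E$. Given that partition, $A$ is $\rho$-spread. The multiset $V$ is independent of both. The last two conditions depend on disjoint sets of blocks, since $B$ is a packing.

By Lemma 5.2, all five conditions therefore hold with probability at most
$$O(\bar\rho)^{k|B_*|}\,(\bar\rho/D)^{|B_P|}\prod_i(3\sigma_i)^{k|B_i|}.$$
Sum over the at most $3^{k|B_*|}$ partitions of $\partial B_*$ and over the partitions of $B$. Conditioning on $\mathcal G$ costs a factor of at most $2$. We obtain
$$\mathbb P(B\subseteq S)\le2\Big(\sum_{i=1}^\ell(3\sigma_i)^ka_i+\frac{\bar\rho}D+O(\bar\rho^k\kappa)\Big)^{|B|}.$$
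Here $(3\sigma_i)^ka_i=O(\sigma_i/D)$, and these terms sum to $O(\sigma_1/D)$. Also $\bar\rho=n^{-\Omega(1)}$ and $\bar\rho^k\kappa=O(j^{2k}\rho^{1/2}/D)=n^{-\Omega(1)}/D$. The proposition follows. ∎

**Proof of Theorem 3.** Take $\sigma_1=1/4$ and let $\mathcal G$ be the set of all good frames. Run the proof above with $M^\Phi=\emptyset$, beginning at $i=0$. Lemma 6.1 applies to $(R_0,X_1)$ because $X_1$ has density $\eta/4\ge\eta\sigma_0/4$.

The output $S$ is now a Steiner system. The final sum gains the single term $(3\sigma_0)^ka_0=O(1/D)$, so $S$ is $O(1/D)$-spread. ∎

## 8. The hitting time

Give the blocks independent uniform labels in $[0,1]$. Let $W(p)$ be the set of blocks with label at most $p$. Let $\tau$ be the least $p$ with $\partial W(p)=\mathcal E$. We must show that w.h.p. $W(\tau)$ contains a Steiner system.

For fixed $t$, any $t$ distinct edges lie in $tD-O(D/n)$ blocks in total. So at $p=(\log N+c)/D$, the $t$-th factorial moment of the number of uncovered edges tends to $\mathrm e^{-ct}$. This gives the known limit [GJ]
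$$\mathbb P\big(\tau\le(\log N+c)/D\big)\to\exp(-\mathrm e^{-c}).\tag{8.1}$$
Thus Corollary 2 follows from Theorem 1.

Set
$$\varepsilon=(\log\log n)^{-1/4},\qquad\sigma_1=\exp(-\varepsilon^{-2}),\qquad p_*=\frac{\log N}D.$$
Then $\sigma_1=(\log n)^{-o(1)}$ and $\sigma_1=o(\varepsilon)$. Put
$$p_1=(1-2\varepsilon)p_*,\qquad p_2=(1-\varepsilon)p_*,\qquad p_3=2p_*,\qquad W_i=W(p_i).$$
By (8.1), w.h.p. $p_2<\tau<p_3$.

Call an edge *low* if it lies in fewer than $\varepsilon\log n$ blocks of $W_1$. For each low edge take the block of smallest label containing it, and let $M_{\rm low}$ be the set of these blocks. We always have $M_{\rm low}\subseteq W(\tau)$.

Sample a frame $\Phi$, with the above value of $\sigma_1$, independently of the labels.

**Lemma 8.1.** *W.h.p. $\Phi$ is good and has a start $M$ with $M_{\rm low}\subseteq M\subseteq W_1\cup M_{\rm low}$.*

*Proof.* Call two edges adjacent if they lie in a common block of $W_3$, and measure distance accordingly. Two given edges lie in $O(\log n/n)$ blocks of $W_3$ in expectation. So w.h.p.:

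**(a)** Any two edges lie in $O(1)$ common blocks of $W_3$.

**Low edges.** By the Chernoff bound, an edge is low with probability at most $N^{-1+o(1)}$. Hence $\mathbb E|\partial M_{\rm low}|\le n^{o(1)}$. The graph $H$ is independent of the labels and is $n^{-\Omega(1)}$-spread. So w.h.p. $\partial M_{\rm low}$ has at most $\sqrt n$ edges and is disjoint from $H$.

The expected number of configurations consisting of two distinct edges joined by one or two blocks of $W_3$ is $O(N\log^2n)$. Given such a configuration, there are $(2-o(1))D$ other blocks containing one of the two edges. If both edges are low, then fewer than $2\varepsilon\log n$ of these blocks lie in $W_1$. This has probability at most $N^{-2+o(1)}$.

So w.h.p. no two low edges are within distance two. Together with $\tau<p_3$, this shows that $M_{\rm low}$ is a packing inside $W_3$.

**Irregular edges.** Fix a good frame. For any edge $e$, an $O(\sigma_1)$ proportion of the blocks through $e$ have another edge outside $R_0$. The probability that at least $\frac\varepsilon2\log n$ of them lie in $W_1$ is at most
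$$O(\sigma_1/\varepsilon)^{(\varepsilon/2)\log n}=n^{-\omega(1)}.$$
So w.h.p.:

**(b)** Every edge lies in at most $\frac\varepsilon2\log n$ blocks of $W_1$ that have another edge outside $R_0$.

Use the terms inner and outer with respect to $(R_0,X_1)$. Put
$$\mu=\sigma_0^{k-1}Dp_1=\Theta(\log n),\qquad\mu'=(\eta\sigma_1)^{k-1}Dp_1=(\log n)^{1-o(1)}.$$
The expected inner and outer degrees in $W_1$ of an edge of $R_0$ are $\mu+o(1)$ and $\mu'+o(1)$.

Call an edge of $R_0$ *irregular* if its inner degree differs from $\mu$ by more than $\mu^{0.95}$, or its outer degree is less than $\mu'/2$. Call an edge *exceptional* if it is low or irregular. With $m=\lceil\log^{1/5}n\rceil$, we claim that w.h.p.:

**(c)** Every edge has fewer than $m$ exceptional edges within distance two.

If (c) fails, there is a sequence of at most $2m$ distinct blocks of $W_3$, each after the first clashing with an earlier one, whose shadow contains $m$ exceptional edges. The expected number of such sequences in $W_3$, with an arbitrary set of $m$ edges of the shadow marked, is at most $N(\log n)^{O(m)}$.

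Condition on the labels of the blocks in one sequence. These blocks contribute at most $2m$ to any degree. By the Chernoff bound, each marked edge is then exceptional with probability $\exp(-\Omega(\log^{0.9}n))$. Each remaining label affects at most $k$ marked edges. By (T2), all marked edges are exceptional with probability $\exp(-\Omega(m\log^{0.9}n))$. Since $m\log^{0.9}n\ge\log^{1.1}n$, this proves (c).

**Constructing the start.** Begin with $M_{\rm low}$. While some irregular edge is uncovered, add an inner block of $W_1$ through it that clashes with no block chosen so far.

We check that this is possible. Throughout, the chosen blocks form a packing in $W_3$, and each contains an exceptional edge. Let $e$ be any uncovered edge. By (c), fewer than $m$ chosen blocks clash with blocks of $W_1$ through $e$. By (a), they rule out only $O(m)$ blocks through $e$. An uncovered irregular edge is not low, so by (b) it has at least $\frac\varepsilon2\log n\gg m$ inner blocks. Hence the procedure succeeds.

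Let $G$ and $Y$ be the uncovered parts of $R_0$ and $X_1$. Let $\mathcal H$ consist of the inner and outer blocks of $W_1$ that clash with no chosen block. Each edge of $G$ has inner degree between $\mu-\mu^{0.95}-O(m)$ and $\mu+\mu^{0.95}$ in $\mathcal H$. Its outer degree is at least $\mu'/2-O(m)=\mu^{1-o(1)}$.

Since $k\ge3$, an outer block through an edge of $Y$ has another edge outside $R_0$. So (b) bounds the degrees in $Y$ by $o(\mu)$. By (a), codegrees are $O(1)$.

Now (T7), with $d=\mu+\mu^{0.95}$, gives a packing in $\mathcal H$ covering $G$. Together with the chosen blocks, it forms the required start. ∎

**Proof of Theorem 1.** The event in Lemma 8.1 is determined by $(W_1,M_{\rm low})$ and the independent frame $\Phi$. By Markov's inequality, w.h.p. $(W_1,M_{\rm low})$ is such that the event holds for a set $\mathcal G$ of frames of probability at least $1/2$.

Condition on such a value of $(W_1,M_{\rm low})$. For each $\Phi\in\mathcal G$ choose a start $M^\Phi$ as in the lemma. Proposition 7.1 gives an $O(\sigma_1/D)$-spread random packing $S$. Every possible value of $S$ extends to a Steiner system by adding blocks of $W_1\cup M_{\rm low}$. No block of $S$ contains a low edge, because $M_{\rm low}\subseteq M^\Phi$.

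Let $\Gamma$ be the set of blocks outside $W_1$ that contain no low edge. Then $S\setminus W_1$ is an $O(\sigma_1/D)$-spread subset of $\Gamma$.

Given $W_1$, the set $M_{\rm low}$ depends only on labels of blocks outside $\Gamma$. So under our conditioning the labels in $\Gamma$ are independent and uniform on $(p_1,1]$. Each block of $\Gamma$ therefore lies in $W_2$ independently, with probability at least $\varepsilon p_*$. Moreover,
$$\frac{\varepsilon p_*}{(\sigma_1/D)\log|\Gamma|}=\Omega(\varepsilon/\sigma_1)\to\infty.$$
By (T1), w.h.p. $W_2$ contains a possible value of $S$.

Hence w.h.p. $W_2\cup M_{\rm low}$ contains a Steiner system. We always have $M_{\rm low}\subseteq W(\tau)$, and w.h.p. $p_2<\tau$. So w.h.p. this system lies in $W(\tau)$. ∎

## References

- **[ALWZ]** R. Alweiss, S. Lovett, K. Wu, J. Zhang, *Improved bounds for the sunflower lemma*, Ann. of Math. 194 (2021).
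- **[DKP]** M. Delcourt, T. Kelly, L. Postle, *Thresholds for $(n,q,2)$-Steiner systems via refined absorption*, arXiv:2402.17858.
- **[DKP2]** M. Delcourt, T. Kelly, L. Postle, *A short proof of the existence of $K_q^r$-absorbers*, arXiv:2412.09710.
- **[DP]** M. Delcourt, L. Postle, *Refined absorption: a new proof of the Existence Conjecture*, arXiv:2402.17855.
- **[DP2]** M. Delcourt, L. Postle, *Finding an almost perfect matching in a hypergraph avoiding forbidden submatchings*, arXiv:2204.08981.
- **[Fi]** H. Finner, *A generalization of Hölder's inequality and some probability inequalities*, Ann. Probab. 20 (1992).
- **[FKNP]** K. Frankston, J. Kahn, B. Narayanan, J. Park, *Thresholds versus fractional expectation-thresholds*, Ann. of Math. 194 (2021).
- **[GJ]** A. Godbole, S. Janson, *Random covering designs*, J. Combin. Theory Ser. A 75 (1996).
- **[GKLO]** S. Glock, D. Kühn, A. Lo, D. Osthus, *The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$*, Mem. Amer. Math. Soc. 284 (2023).
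- **[Go]** D. H. Gottlieb, *A certain class of incidence matrices*, Proc. Amer. Math. Soc. 17 (1966).
- **[HSS]** B. Haeupler, B. Saha, A. Srinivasan, *New constructive aspects of the Lovász Local Lemma*, J. ACM 58 (2011).
- **[JKV]** A. Johansson, J. Kahn, V. Vu, *Factors in random graphs*, Random Structures Algorithms 33 (2008).
- **[JP]** V. Jain, H. T. Pham, *Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings*, SODA 2024.
- **[Ka]** J. Kahn, *Hitting times for Shamir's problem*, Trans. Amer. Math. Soc. 375 (2022); *Asymptotics for Shamir's problem*, Adv. Math. 422 (2023).
- **[Ke14]** P. Keevash, *The existence of designs*, arXiv:1401.3665.
- **[Ke22]** P. Keevash, *The optimal edge-colouring threshold*, preprint (2022).
- **[KKKMO]** D. Y. Kang, T. Kelly, D. Kühn, A. Methuku, D. Osthus, *Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor*, Trans. Amer. Math. Soc. 376 (2023).
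- **[Pa]** A. Pajor, *Sous-espaces $\ell_1^n$ des espaces de Banach*, Hermann, 1985.
- **[Si]** M. Simkin, *$(n,k,k-1)$-Steiner systems in random hypergraphs*, preprint (2017).
- **[SSS]** A. Sah, M. Sawhney, M. Simkin, *Threshold for Steiner triple systems*, Geom. Funct. Anal. 33 (2023); arXiv:2204.03964.
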